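# Decoding Gabidulin codes one error beyond the unique decoding radius is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $[n,k]$ Gabidulin code can be decoded in polynomial time from $t=\lfloor (n-k)/2\rfloor$ rank errors. We prove that decoding $t+1$ errors is NP-complete, over every fixed base field and at every fixed rational rate. Hardness was previously known at the opposite end of the range, one below the covering radius, for codes of dimension one. Our result determines the worst-case complexity at every rational pair of rate and relative radius. The reduction is deterministic and, like the multiple-field-extension technique from multi-source network error correction, uses a tower of fields.

## 1. Introduction

Fix a finite field $\mathbb F=\mathbb F_q$ of characteristic $p$, and write $x^{[i]}=x^{q^i}$. Dimensions are over $\mathbb F$ unless stated otherwise. Let $L=\mathbb F_{q^m}$. The *rank* of a vector in $L^n$ is the dimension of the span of its entries. A *linearized polynomial* has the form $f=\sum f_i x^{[i]}$, and its *$q$-degree* is the largest $i$ with $f_i\ne0$.

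For $g\in L^n$ of rank $n$, the Gabidulin code is
$$\mathrm{Gab}_k(g)=\{(f(g_1),\dots,f(g_n)) : f \text{ linearized over } L,\ \deg_q f<k\}.$$
Its minimum rank distance is $d=n-k+1$. Put $t=\lfloor (n-k)/2\rfloor$.

> **Dec-Gab.** Given $L$, $g$, $k$, a word $y\in L^n$ and an integer $w$, is there $c\in\mathrm{Gab}_k(g)$ with $\operatorname{rank}(y-c)\le w$?

The problem is in NP. It is in P for $w\le t$ [2], and the answer is always yes for $w\ge n-k$. Renner et al. [3] raised the question of where it becomes hard between these radii, and gave an exponential-time algorithm. For Reed–Solomon codes, the analogous problem stays easy up to the Johnson radius [8].

### Best previous results

* Gaborit [4] proved that Dec-Gab is NP-complete for every fixed $q$, already for $k=1$. His radius is $w=n-2=d-2$, one below the covering radius.
* For general $L$-linear codes, Gaborit and Zémor [5] proved hardness of rank decoding under randomized reductions. Deterministic reductions are due to Gaborit [4] and to Gandikota, Jha and Venkitesh [6].
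* Raviv and Wachter-Zeh [7] found Gabidulin codes with exponentially many codewords in a ball of radius $t+1$. This rules out listing all nearby codewords efficiently. It does not rule out finding one, or deciding whether one exists.

### New results

We reduce from Exact Cover by 3-Sets (X3C), which is NP-complete [15]. An instance consists of distinct triples $I_1,\dots,I_N\subseteq\{1,\dots,3\kappa\}$, with $1\le\kappa\le N$. An *exact cover* is a set of $\kappa$ indices whose triples cover every element.

**Theorem 1.** Given an X3C instance with $N$ triples, and integers $n,k,w$ with
$$2w\ge n-k+2,\qquad \min(k,\;n-k-w)\ge 1600N^6,$$
one can construct in deterministic time $\mathrm{poly}(n)$ an equivalent Dec-Gab instance with these parameters and with $m=O\big(n^2/(n-k-w)\big)$. The number of codewords within distance $w$ of the word is at most the number of exact covers.

**Corollary.** Fix a rational $R\in(0,1)$, and consider codes with $k=Rn$.

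1. Dec-Gab is NP-complete for $w=t+1$, even with $m=O(n)$.
2. For fixed rational $\rho$, Dec-Gab with $w=\rho n$ is NP-complete if $(1-R)/2<\rho<1-R$, and is in P otherwise.
3. Unless NP = RP, no polynomial-time algorithm corrects $t+1$ errors, even under the promise that exactly one codeword lies within that distance.

*Proof.* For the hardness claims in 1 and 2, apply Theorem 1 with a suitable $n=\Theta(N^6)$ making $n-k$ even. For 3, combine the Valiant–Vazirani reduction [16], a parsimonious reduction from SAT to X3C [17], and the last sentence of Theorem 1. The decoder's output can be checked in polynomial time. ∎

The codes in part 1 have odd $d$. For even $d$, the radius $t+1$ equals $d/2$ and needs a separate construction.

**Theorem 2.** Dec-Gab is NP-complete on instances with $d$ even and $w=d/2$, even when $d=O(\log n)$ and $m=(1+o(1))n$.

Hardness near half the distance also holds for full-length codes, where the evaluation space is the whole field.

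**Theorem 3.** For every $\varepsilon>0$, Dec-Gab is NP-complete on instances with $n=m$, $k=1$ and $w\le d/2+d^{\varepsilon}$.

Theorems 1 and 2 do not depend on [4–6]. Theorem 3 amplifies the result of [4].

### Method and credit

Dikaliotis et al. [1] give each source in a network its own level in a tower of fields, with a Gabidulin code at each level. The receiver solves for the top level, removes it, and descends. We also use a tower of fields, here to control the unknown error. In a tower
$$\mathbb F\subset K\subset H\subset E\subset L,$$
each level imposes one constraint, and the proof peels them off from the top:

* $L/E$ forces the error's locator space to be a $K$-line $hK$ plus one further vector.
* $E/H$ makes that vector record a ratio of conjugates of $h$, on which we can impose $\mathbb F$-affine conditions.
* $H/K$ forces this ratio to have norm one.
* $K/\mathbb F$ turns the norm equation into a polynomial factorization that encodes exact cover.

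Subfield lines as a source of many nearby codewords come from [7]. Using a dense cluster of codewords in a reduction is an idea from [10]. Reading a subset sum from a coefficient of a product follows [9]. The field in Section 5 is the one used for folded Reed–Solomon codes [11].

## 2. Preliminaries

We use three standard facts.

**(F1) Subspace polynomials** [12]. For a subspace $U\subseteq L$, the polynomial $\Gamma_U=\prod_{u\in U}(x-u)$ is linearized of $q$-degree $\dim U$. The linearized polynomials vanishing on $U$ are exactly the compositions $f\circ\Gamma_U$ with $f$ linearized. For $v\notin U$,
$$\Gamma_{U\oplus\mathbb Fv}=\Gamma_U^{\,q}-\Gamma_U(v)^{q-1}\Gamma_U .$$

**(F2) Parity checks** [2]. Let $b_1,\dots,b_n$ be a basis of a subspace $B\subseteq L$, and let $1\le r<n$. Then
$$C(B,r)=\Big\{c\in L^n:\ \sum_i c_ib_i^{[l]}=0\ \text{ for } 0\le l<r\Big\}$$
equals $\mathrm{Gab}_{n-r}(g)$. Here $g$ is any nonzero solution of $\sum_i g_ib_i^{[l]}=0$ for $r-n<l<r$.

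**(F3) Computation.** In fixed characteristic, irreducible polynomials of given degree can be constructed [13], and roots can be found [14], in deterministic polynomial time. So we can construct towers of fields of polynomial degree, with a generator for each field.

Given $s=(s_0,\dots,s_{r-1})\in L^r$, linear algebra produces a word $y$ with *syndrome* $s$, meaning $\sum_i y_ib_i^{[l]}=s_l$ for all $l<r$. For $\deg_q f<r$, put $S(f)=\sum_l f_ls_l$. Call a $w$-dimensional subspace $U\subseteq B$ *admissible* if
$$S(x^{[a]}\circ\Gamma_U)=0\qquad(0\le a<r-w).\tag{1}$$
This is Gabidulin's key equation.

**Lemma 1.** Let $w\le r$. Then $y$ is within distance $w$ of $C(B,r)$ if and only if an admissible subspace exists. The number of codewords within that distance is at most the number of admissible subspaces.

*Proof.* A vector has rank at most $w$ if and only if it equals $eM$, with $e\in L^w$ and $M\in\mathbb F^{w\times n}$ of rank $w$. Its syndrome is $\big(\sum_i e_iu_i^{[l]}\big)_{l<r}$, where $u=Mb$ is a basis of a $w$-dimensional subspace $U\subseteq B$.

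So a given $U$ yields a vector of syndrome $s$ exactly when $s$ lies in the $L$-span of the vectors $(u^{[l]})_{l<r}$, $u\in U$. By duality, this means that $S$ kills every linearized polynomial of $q$-degree less than $r$ that vanishes on $U$. By (F1), this is (1).

Two vectors of syndrome $s$ arising from the same $U$ differ by a codeword of rank at most $w<r+1$. Hence they are equal. ∎

The next lemma lets us lengthen a code without creating new $K$-subspaces.

**Lemma 2.** Let $K=\mathbb F_{q^j}$, and let $W\subseteq E$ be $K$-spaces. One can compute an $\mathbb F$-subspace $W'\subseteq E$ of dimension $(1-1/j)(\dim E-\dim W)$ such that $W\cap W'=0$ and every $K$-subspace of $W\oplus W'$ lies in $W$.

*Proof.* Write $E=W\oplus\bigoplus_i K\omega_i$. Take an $\mathbb F$-hyperplane $K^\circ\subset K$ and put $W'=\bigoplus_i K^\circ\omega_i$. The projection of a $K$-subspace of $W\oplus W'$ to $K\omega_i$ is a proper $K$-subspace of $K\omega_i$, so it is zero. ∎

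## 3. Exact cover as a norm equation

Fix an X3C instance. In $\mathbb F[X,Y]$, define
$$f_i=1+\sum_{a\in I_i}X^a,\qquad P_i=1+f_iY+Y^3,\qquad R_i=1+f_iY^2+Y^3 .$$
For $\deg_Y A\le 3N$, put $A^*=Y^{3N}A(X,1/Y)$. Let
$$P=\prod_i P_i,\qquad D=PP^*=\prod_iP_iR_i.$$

For a field $K\supseteq\mathbb F$, let $\mathcal V_K$ consist of all $A\in K[X,Y]$ with $\deg_XA\le3N^2$ and $\deg_YA\le3N$ that satisfy
$$A\equiv A(0,0)\Big(1+\big(\kappa+\textstyle\sum_{a=1}^{3\kappa}X^a\big)Y\Big)\pmod{Y^2},\tag{2}$$
$$A(0,Y)=A(0,0)\,(1+Y+Y^3)^{\kappa}(1+Y^2+Y^3)^{N-\kappa}.\tag{3}$$
This is a $K$-vector space of $K$-dimension at most $16N^3$. It contains an element with $A(0,0)=1$, namely
$$(1+Y+Y^3)^{\kappa}(1+Y^2+Y^3)^{N-\kappa}+Y\textstyle\sum_{a=1}^{3\kappa}X^a.$$
For $J\subseteq\{1,\dots,N\}$, put $A_J=\prod_{i\in J}P_i\prod_{i\notin J}R_i$.

**Lemma 3.**

(a) If $J$ is an exact cover, then $A_J\in\mathcal V_{\mathbb F}$, $A_J(0,0)=1$ and $A_JA_J^*=D$.

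(b) If some $A\in\mathcal V_K$ divides $D$, then an exact cover exists. If also $A(0,0)=1$ and $AA^*=D$, then $A=A_J$ for an exact cover $J$.

*Proof.* Part (a) follows by expanding the product.

For (b), each $P_i$ and $R_i$ is a monic cubic in $Y$ with constant term 1. If it were reducible, it would have a root in $K[X]$ dividing 1. Such a root is a nonzero constant, which would make $f_i$ constant. So these are $2N$ pairwise non-associate irreducibles, and
$$A=c\prod_{i\in J}P_i\prod_{i\in J'}R_i,\qquad c=A(0,0)\neq0,$$
for some sets $J,J'$.

Comparing degrees in (3) gives $|J|+|J'|=N$. The ratio of the two cubics in (3) is nonconstant, so (3) then gives $|J|=\kappa$. By (2), every $X^a$ with $1\le a\le 3\kappa$ occurs in $\sum_{i\in J}f_i$. Hence $J$ is an exact cover.

Finally, $AA^*=c^2\prod_{i\in J}P_iR_i\prod_{i\in J'}P_iR_i$. This equals $D$ only if $J'$ is the complement of $J$. ∎

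Now let $Q=q^j$, $K=\mathbb F_Q$ and $H=\mathbb F_{Q^2}$. For $u\in H$, write $\bar u=u^Q$ and call $u\bar u$ its *norm*.

**Lemma 4.** If $j\ge1600N^6$, one can compute in polynomial time an affine $\mathbb F$-subspace $\Lambda=\lambda_0+Z\subseteq H$, with $\dim Z<16N^3$, whose elements of norm one are in bijection with the exact covers.

*Proof.* Let $\alpha$ generate $H$ over $\mathbb F$. The elements $\theta_0=\bar\alpha/\alpha$ and $\theta_1=(\bar\alpha+1)/(\alpha+1)$ have norm one, and
$$\alpha(\theta_0-\theta_1)=\theta_1-1\ne0.$$
So together they generate $H$. One of them, say $\theta$, therefore has degree at least $\sqrt{2j}>56N^3$ over $\mathbb F$.

Put $M=6N^2+1$, and define the ring homomorphism
$$\mathrm{ev}:\mathbb F[X,Y]\to H,\qquad \mathrm{ev}(A)=A(\theta+\theta^{-1},\theta^M).$$
It is injective on polynomials with $\deg_X\le6N^2$ and $\deg_Y\le6N$. Indeed, the monomials $X^aY^b$ become Laurent polynomials in $\theta$ with distinct top exponents $a+Mb$. All exponents lie strictly between $-M$ and $M(6N+1)$, and $M(6N+2)\le56N^3$.

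For $\deg_YA\le3N$, the conjugate of $\mathrm{ev}(A)$ is $\theta^{-3NM}\mathrm{ev}(A^*)$. Define
$$\Lambda=\{\mathrm{ev}(A)/\mathrm{ev}(P):\ A\in\mathcal V_{\mathbb F},\ A(0,0)=1\}.$$
The element given by $A$ has norm $\mathrm{ev}(AA^*)/\mathrm{ev}(D)$. By injectivity, this is 1 exactly when $AA^*=D$. Apply Lemma 3. ∎

## 4. Proof of Theorem 1

Put $j=n-k-w+1$ and $n_0=k+2j$. The hypotheses give $j\ge1600N^6$ and $n_0\le n$. We first build an instance of length $n_0$, dimension $k$ and radius $j+1$. Its unique decoding radius is $j$.

### 4.1 The tower

Take $K\subset H$ and $\Lambda=\lambda_0+Z$ from Lemma 4. Let $m_1$ be the least multiple of $2pj$ that is at least $2n$, so that $m_1\le(p+2)n$. Put
$$E=\mathbb F_{q^{m_1}},\qquad L=\mathbb F_{q^{5m_1}}.$$

**Lemma 5.** One can find in polynomial time $\zeta\in L$ such that $1,\zeta,\zeta^q,\zeta^Q,\zeta^{qQ}$ are linearly independent over $E$.

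*Proof.* Let $\Delta(x)$ be the determinant with rows
$$\big(1,\ x^{[im_1]},\ x^{[im_1+1]},\ x^{[im_1+j]},\ x^{[im_1+j+1]}\big),\qquad i=0,\dots,4 .$$
At $x=\zeta$ the rows are conjugate over $E$, so it suffices to have $\Delta(\zeta)\ne0$.

The twenty bracketed indices are distinct and less than $5m_1$. Hence the 120 terms of $\Delta$ have distinct exponents, all less than $|L|$. So $\Delta$ is a nonzero function on $L$.

In the $\mathbb F$-coordinates of $x$, this function is a polynomial of total degree at most 4. Reduce it so that all individual degrees are less than $q$, choose a monomial that occurs, and set the variables outside that monomial to zero. The result is still a nonzero function. So it suffices to try the $O(m_1^4)$ elements with at most four nonzero coordinates. ∎

Define $\partial:E\to E$ by $\partial z=z^{Q^2}-z$. This map is $H$-linear, with kernel $H$ and image $\ker\mathrm{Tr}_{E/H}$. Since $p$ divides $[E:H]$, the trace vanishes on $H$, so the image contains $H$. Put
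$$W=\partial^{-1}(H),\qquad B_1=\partial^{-1}(Z).$$
Then $W$ is a $K$-space, $\dim W=4j$ and $\dim B_1=2j+\dim Z$. Choose $z_0\in W$ with $\partial z_0=1+\lambda_0$.

Lemma 2, applied to $W\subseteq E$, gives a space $W'$ of dimension at least $(m_1-4j)/2\ge k$. Choose $B_2\subseteq W'$ of dimension $k-1-\dim Z$, and put $B_0=B_1\oplus B_2$. Then $\dim B_0=n_0-1$, and
$$B_0\cap W=B_1,\qquad\qquad hK\subseteq B_0\iff h\in H.\tag{4}$$
To check the second claim, suppose $hK\subseteq B_0$. Lemma 2 gives $hK\subseteq B_1$. Then $\partial(hK)$ is a $K$-space inside $Z$. Since $\dim Z<j$, it is zero, so $h\in H$. The converse holds because $H\subseteq B_1$.

### 4.2 The instance

Put
$$B=B_0\oplus\mathbb F(\zeta+z_0).$$
The code is $C(B,2j)$, a Gabidulin code of length $n_0$ and dimension $k$. The radius is $j+1$. The word $y$ is any word with syndrome
$$s_l=\begin{cases}\zeta^{[l]}&0\le l<j,\\ \zeta^{[l]}+1&j\le l<2j.\end{cases}$$

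Let $U\subseteq B$ have dimension $j+1$, and write $\Gamma_U=\sum_i\gamma_ix^{[i]}$, so $\gamma_{j+1}=1$. For $0\le a\le j-2$,
$$S(x^{[a]}\circ\Gamma_U)=\Big(\Gamma_U(\zeta)+\sum_{i\ge j-a}\gamma_i\Big)^{[a]}.$$
Comparing consecutive values of $a$ shows that $U$ is admissible if and only if both of the following hold:
$$\Gamma_U=x^{qQ}+\gamma_jx^Q+\gamma_1x^q+\gamma_0x,\tag{5}$$
$$\Gamma_U(\zeta)+1+\gamma_j=0.\tag{6}$$

### 4.3 The top level

**Lemma 6.** The admissible subspaces are exactly the spaces $hK\oplus\mathbb F(\zeta+z)$ with $h\in H\setminus\{0\}$, $z\in z_0+B_0$ and
$$z^Q-\lambda z=1,\qquad\text{where }\lambda=\bar h/h.\tag{7}$$

*Proof.* Let $U$ be admissible. By (5), (6) and Lemma 5, the coefficients $\gamma_j,\gamma_1,\gamma_0$ do not all lie in $E$. In particular $U\not\subseteq E$. Therefore
$$U=U_0\oplus\mathbb F(\zeta+z),\qquad U_0=U\cap B_0,\quad\dim U_0=j,\quad z\in z_0+B_0 .$$

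Choose an $E$-linear map $\varphi:L\to E$ with $\varphi(1)=0$ that does not kill all three coefficients. For $u\in U_0\subseteq E$, apply $\varphi$ to the equation $\Gamma_U(u)=0$. This gives
$$\varphi(\gamma_j)u^Q+\varphi(\gamma_1)u^q+\varphi(\gamma_0)u=0 .$$
So a nonzero linearized polynomial of $q$-degree at most $j$ vanishes on $U_0$. By (F1) it is a scalar multiple of $\Gamma_{U_0}$. Thus
$$\Gamma_{U_0}=x^Q+\beta x^q-\lambda x$$
for some $\beta,\lambda\in E$.

Again by (F1), $\Gamma_U=\Gamma_{U_0}^{\,q}-\mu\Gamma_{U_0}$ for some $\mu$. Since $j\ge3$, its coefficient of $x^{q^2}$ is $\beta^q$, and (5) forces $\beta=0$. Hence $U_0$ is the root space of $x^Q-\lambda x$, which is a $K$-line $hK$. By (4), $h\in H$, and so $\lambda=\bar h/h$.

It remains to decide which spaces $U=hK\oplus\mathbb F(\zeta+z)$ of this form are admissible. Put
$$\Gamma=x^Q-\lambda x,\qquad \xi=\Gamma(\zeta),\qquad\mu=(\xi+\Gamma(z))^{q-1}.$$
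Lemma 5 gives $\xi\notin E$. We have $\Gamma_U=\Gamma^q-\mu\Gamma$, so (5) holds with $\gamma_j=-\mu$. Condition (6) becomes
$$(\xi+1)^q-\mu(\xi+1)=0 .$$
The roots of $x^q-\mu x$ form the line $\mathbb F\,(\xi+\Gamma(z))$. Since $\xi\notin E$ and $\Gamma(z)\in E$, this line contains $\xi+1$ exactly when $\Gamma(z)=1$. That is (7). ∎

### 4.4 The lower levels

Suppose $\lambda\in H$ has norm one and $z\in E$ satisfies $z^Q=\lambda z+1$. Then $z^{Q^2}=\bar\lambda(\lambda z+1)+1$, so
$$\partial z=1+\bar\lambda.\tag{8}$$

**Soundness.** Let $U$ be admissible, with $h,z,\lambda$ as in Lemma 6. By (8), $z\in W$. So $z-z_0\in B_0\cap W=B_1$. Applying $\partial$ gives $\bar\lambda-\lambda_0\in Z$. Thus $\bar\lambda$ is an element of $\Lambda$ of norm one, and Lemma 4 yields an exact cover.

Moreover, $\lambda$ determines $hK$, and by (7) it determines $z$ modulo $hK$. So it determines $U$. By Lemmas 1 and 4, there are at most as many nearby codewords as exact covers.

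**Completeness.** An exact cover gives $\lambda\in H$ of norm one with $\bar\lambda\in\Lambda$. By Hilbert's Theorem 90, $\lambda=\bar h/h$ for some nonzero $h\in H$. The trace $\mathrm{Tr}_{E/K}$ vanishes on $H$, so some $v\in E$ satisfies $v^Q-v=1/\bar h$.

Then $z=hv$ satisfies (7). By (8), $\partial(z-z_0)\in Z$, so $z\in z_0+B_1$. Lemma 6 gives an admissible subspace.

This proves the theorem when $2w=n-k+2$, with $m\le5(p+2)n$.

### 4.5 Larger radii

Write the code above as $\mathrm{Gab}_k(g)$, and let $G\subseteq L$ be the span of the entries of $g$. View $y$ as an $\mathbb F$-linear map $G\to L$. A linearized polynomial of $q$-degree less than $k$ gives a codeword within distance $j+1$ exactly when it agrees with $y$ on a subspace of dimension
$$n_0-j-1=k+j-1=n-w .$$

Extend $G$ to an $n$-dimensional space $G'\subseteq L$, and extend $y$ linearly to a map $G'\to L$. Put $e=\lceil k/(j-1)\rceil$, and let $L'/L$ be an extension with basis $1,\eta_0,\dots,\eta_e$. The new code is the $k$-dimensional Gabidulin code over $L'$ on a basis of $G'$. The new word is
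$$y'(v)=y(v)+\sum_{i=0}^e\eta_i\,\Gamma_G(v)^{[i(j-1)]}\qquad(v\in G').$$
Since $y'=y$ on $G$, every old solution gives a new one at radius $w$.

Conversely, suppose $\phi+\sum_i\eta_i\phi_i$ agrees with $y'$ on a subspace $V$ of dimension $k+j-1$, where $\phi$ and the $\phi_i$ are linearized over $L$ of $q$-degree less than $k$. Then $\phi_i(v)=\Gamma_G(v)^{[i(j-1)]}$ on $V$.

For $i<e$, the polynomial $\phi_{i+1}-x^{[j-1]}\circ\phi_i$ therefore vanishes on $V$. Its $q$-degree is less than $\dim V$, so it is zero. Hence $\phi_e=x^{[e(j-1)]}\circ\phi_0$. Since $e(j-1)\ge k$, all the $\phi_i$ are zero.

It follows that $V\subseteq G$ and that $\phi$ is an old solution. So the two instances have the same solutions. The new field has degree $5m_1(e+2)=O\big(n^2/(n-k-w)\big)$. ∎

## 5. Proof of Theorem 2

We reduce from X3C through Lemma 3, using a new tower $\mathbb F\subset K\subset L$.

**The fields.** Put $\delta=6N^2$, which bounds the total degree of $A$ and $A^*$ for $A\in\mathcal V_K$. Also $\deg D\le2\delta$. In this section let $M=6\delta+1$, and let $Q=q^j$ be the least power of $q$ exceeding $M^5$.

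Put $K=\mathbb F_Q$, and find a generator $\alpha$ of $K^\times$ by exhaustive search. Let $L=K(\tau)$, where $\tau^{Q-1}=\alpha$. Since $\tau^{Q^i}=\alpha^i\tau$, we have $[L:K]=Q-1\ge M^5$.

Define $K$-algebra maps on $K[T_0,\dots,T_4]$ by
$$\sigma(T_i)=\alpha^{M^i}T_i,\qquad \pi(T_i)=\tau^{M^i}.$$
Then $\pi(\sigma f)=\pi(f)^Q$, and $\pi$ is injective on polynomials with all individual degrees less than $M$.

Identify $X=T_0+T_1$ and $Y=T_2+T_3$. The linear forms $X,Y,\sigma X,\sigma Y$ are independent, so
$$K[T_0,\dots,T_3]=K[X,Y]\otimes_KK[\sigma X,\sigma Y].\tag{9}$$

**The instance.** Let $\mathcal P$ be the space of polynomials in $T_0,\dots,T_3$ of total degree at most $3\delta$. Put
$$W=\pi(\mathcal V_K\oplus T_4\mathcal P),\qquad \omega=\pi(T_4\,D\,\sigma D)\ne0,\qquad\beta=\omega^{Q-1}.$$
Let $B=W\oplus W'$, where $W'$ comes from Lemma 2 applied to $W\subseteq L$.

Take the code $C(B,4j-1)$ and the radius $w=2j$. Here $d=4j$, $m=j(Q-1)$ and $n\ge(1-1/j)m$. Since $j=\Theta(\log m)$, the parameters are as claimed. The syndrome has just two nonzero entries:
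$$s_{j-1}=1,\qquad s_{3j-1}=-\beta^{[j-1]}.$$

**Admissible subspaces.** Write $\Gamma_U=\sum\gamma_ix^{[i]}$, with $\gamma_{2j}=1$ and $\gamma_i=0$ outside $0\le i\le2j$. Equation (1) reads
$$\gamma_{j-1-a}^{[a]}=\beta^{[j-1]}\,\gamma_{3j-1-a}^{[a]}\qquad(0\le a\le2j-2).$$
This says exactly that $\Gamma_U=x^{Q^2}+\gamma_jx^Q+\beta x$. Such a $U$ is a two-dimensional $K$-space, so it lies in $W$.

By (F1) over $K$, the subspace polynomial of any $Ku\oplus Kv$ has this shape, with $x$-coefficient $(uv^Q-u^Qv)^{Q-1}$. So an admissible subspace exists if and only if some $u,v\in W$ satisfy $uv^Q-u^Qv\in K^\times\omega$.

Write $\{f,g\}=f\,\sigma g-g\,\sigma f$. By the injectivity of $\pi$, the condition is that
$$\{A_1+T_4G_1,\ A_2+T_4G_2\}=c\,T_4\,D\,\sigma D\tag{10}$$
for some $A_1,A_2\in\mathcal V_K$, $G_1,G_2\in\mathcal P$ and $c\in K^\times$.

**Completeness.** Let $A=A_J$ for an exact cover $J$. The map $\sigma$ multiplies each monomial of $T_4\mathcal P$ by some $\alpha^e$ with $0<e<M^5$, and $\alpha^e\ne1$. Hence there is a polynomial $G$, with the same monomials as $A^*\sigma(A^*)$, such that
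$$(\sigma-1)(T_4G)=T_4\,A^*\sigma(A^*).$$
Then $AG\in\mathcal P$, and
$$\{A,\ T_4AG\}=A\,\sigma A\cdot(\sigma-1)(T_4G)=T_4\,D\,\sigma D .$$

**Soundness.** Suppose (10) holds. Setting $T_4=0$ gives $\{A_1,A_2\}=0$, that is, $\pi(A_1)\pi(A_2)^Q=\pi(A_1)^Q\pi(A_2)$. So $\pi(A_1)$ and $\pi(A_2)$ are $K$-dependent, and hence so are $A_1$ and $A_2$. The bracket is $K$-bilinear and alternating, so after a change of basis we may assume $A_2=0$.

The coefficient of $T_4$ in (10) now shows that $D\,\sigma D$ lies in the ideal $(A_1,\sigma A_1)$ of $K[T_0,\dots,T_3]$. By (9), the quotient by this ideal is $\mathcal O\otimes_K\mathcal O$, where $\mathcal O=K[X,Y]/(A_1)$. The image of $D\,\sigma D$ is $D\otimes D$, which vanishes only if $D=0$ in $\mathcal O$. So $A_1$ divides $D$, and Lemma 3(b) gives an exact cover. ∎

## 6. Proof of Theorem 3

We reduce from Dec-Gab with $k=1$, which is NP-complete for every fixed $q$ [4]. Take an instance over a field $K_0$, with vectors $g,y\in K_0^{n_0}$ and radius $w_0<n_0$.

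For an $\mathbb F$-subspace $V$ of a plane over an extension field, let $\nu(V)$ be the largest dimension of its intersection with a line through the origin over that field. Put
$$V=\operatorname{span}_{\mathbb F}\{(g_i,y_i)\}\subseteq K_0^2,\qquad s=n_0-w_0.$$
The line of slope $\lambda$ meets $V$ in dimension $n_0-\operatorname{rank}(y-\lambda g)$, and the vertical line meets $V$ trivially. So the instance is positive exactly when $\nu(V)\ge s$.

**First extension: doubling the gap.** Put $c=2n_0$. Choose $K=K_0(\theta)$ with $[K:K_0]\ge3$, such that $j=[K:\mathbb F]$ is polynomially bounded and exceeds $\max(2c,c^{1/\varepsilon})$. Let $Z=V\oplus\theta V\subseteq K^2$, which has dimension $c$. We claim that $\nu(Z)=2\nu(V)$.

The inequality $\ge$ is clear. For the other direction, consider the nonzero elements $a+\theta b$ of $Z$ on one $K$-line. The determinant of any two is zero. It is a polynomial in $\theta$ of degree at most 2 over $K_0$, so all its coefficients vanish.

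Hence the leading vectors of these elements ($b$ if $b\neq0$, and $a$ otherwise) lie on one $K_0$-line $\ell_0$. The map $a+\theta b\mapsto b$ on this intersection then has both its kernel and its image inside $V\cap\ell_0$. This proves the claim.

**Second extension: the word.** Let $H/K$ be quadratic, with conjugation $x\mapsto\bar x$. Identify $K^2$ with $H$ as a $K$-space.

Choose a $c$-dimensional subspace $\Sigma$ of $\{(x,x^q):x\in K\}$. It meets every $K$-line in dimension at most 1. Take orthogonal complements under the form $\mathrm{Tr}_{H/\mathbb F}(xx')$. The complement of a $K$-line $\ell$ is a $K$-line, so
$$\dim(\Sigma^\perp\cap\ell)=2j-\dim(\Sigma+\ell^\perp)\le j-c+1.\tag{11}$$

Let $\psi:H\to H$ be $\mathbb F$-linear with kernel $\Sigma^\perp$ and image $Z$. The full-length code of dimension one consists of the maps $x\mapsto\lambda x$ on $H$, and has $d=n=m=2j$. Take the word $x\mapsto\bar x+\psi(x)$ and the radius
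$$w=j+c-2s\le d/2+d^\varepsilon .$$

**Correctness.** Put $e_\lambda(x)=\bar x-\lambda x$. The distance to the codeword $\lambda x$ is $\operatorname{rank}(e_\lambda+\psi)$.

If $\lambda\bar\lambda\ne1$, then $e_\lambda$ is invertible, and this rank is at least $2j-c>w$.

If $\lambda\bar\lambda=1$, the kernel of $e_\lambda$ is a $K$-line. Its image is the $K$-line $\ell_\lambda=\{v:\bar v=-\bar\lambda v\}$, and every $K$-line arises in this way. Put $i_\lambda=\dim(Z\cap\ell_\lambda)$. Then
$$j+c-i_\lambda-1\ \le\ \operatorname{rank}(e_\lambda+\psi)\ \le\ j+c-i_\lambda .$$
The upper bound holds because the image lies in $\ell_\lambda+Z$. For the lower bound, $e_\lambda$ maps $\ker(e_\lambda+\psi)$ into $Z\cap\ell_\lambda$, with kernel $\ker e_\lambda\cap\Sigma^\perp$; now use (11).

If $\nu(V)\ge s$, some $i_\lambda$ is at least $2s$, and that distance is at most $w$. Otherwise every $i_\lambda$ is at most $2s-2$, and every distance is at least $w+1$. ∎

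## 7. What remains open

We do not prove hardness at radius exactly $d/2$ for a fixed rate below one, or at radius $t+1$ when $n=m$. All our results concern the worst case. They do not establish hardness for random evaluation points or for the error distributions used in cryptography.
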